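\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\addtokomafont{title}{\rmfamily\itshape}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theomain}{Theorem}
\renewcommand{\thetheomain}{\Alph{theomain}}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\esp}{\operatorname{\mathbb{E}}}
\newcommand{\wass}{\operatorname{W}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}

\title{Empirical measures: the parametric term behind the curse of dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}

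\begin{document}
\maketitle

\begin{abstract}
We expand to order $1/n$ the expected squared $2$-Wasserstein distance between the uniform measure on a flat torus and the empirical measure of $n$ independent samples, in every dimension $d\ge2$. It equals $c_dn^{-2/d}+R/n$ when $d\ge3$ and $(\frac1{4\pi}\log n+c_2+R)/n$ when $d=2$, up to an error $n^{-1-1/d+o(1)}$. Here $c_d$ does not depend on the torus, and $R$ is its Robin constant. This is the one-sample form of a prediction of Caracciolo, Lucibello, Parisi and Sicuro. In dimension $2$ we also prove the original two-sample form: the expected cost of the optimal quadratic matching, minus $\frac1{2\pi}\log n$, converges.

The method is to compare a torus with its finite covers. The main ingredient is a deterministic estimate saying that two distant atoms interact in the transport cost through the Green function.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
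\section{Introduction}

\subsection{Empirical measures and regular observables}

Let $d\ge2$, let $\Lambda\subset\R^d$ be a lattice of covolume $1$, and let $\lambda$ be the Lebesgue measure on the flat torus $\R^d/\Lambda$. Given independent random points $(X_k)_{k\ge1}$ of law $\lambda$, we ask how fast
\[\hat\mu_n=\frac1n\sum_{k=1}^n\delta_{X_k}\]
approaches $\lambda$.

The answer depends on the observables. Kloeckner \cite{Klo} splits test functions into low frequencies and a remainder, and obtains the parametric rate $1/\sqrt n$ when they have $s>d/2$ derivatives. Below this threshold the small scales dominate and the curse of dimensionality appears. For the dual Sobolev norms, the parametric rate is an identity:
\begin{equation}
\esp\big[\lVert\hat\mu_n-\lambda\rVert_{\dot H^{-s}}^2\big]=\frac{\zeta_\Lambda(s)}n,
\qquad \zeta_\Lambda(s)=\sum_{k\in\Lambda^*\setminus\{0\}}(2\pi|k|)^{-2s}\qquad(s>d/2).
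\label{eq:zeta}
\end{equation}
The Wasserstein metric $\wass_2$ linearizes to the $\dot H^{-1}$ norm, which is on the wrong side of the threshold. The series diverges, and $\esp[\wass_2^2(\hat\mu_n,\lambda)]$ has order $\log n/n$ when $d=2$ \cite{AKT} and $n^{-2/d}$ when $d\ge3$.

In 2014, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted that \eqref{eq:zeta} nevertheless survives. The divergent part of the series should be replaced by a contribution of the small scales, and its finite part should remain as the next term of the expansion. They stated this for the distance between two samples; for one sample the explicit coefficients are halved. Benedetto et al.\ \cite{BCC} further predicted how the constant term in dimension $2$ depends on the surface. Our goal is to prove these second-order expansions.

\subsection{One sample, in every dimension}

For a lattice $\Gamma$ of covolume $N$, let $G_\Gamma$ be the Green function of $\R^d/\Gamma$, defined by $-\Delta G_\Gamma=\delta_0-1/N$ and $\int G_\Gamma=0$. Let $G_\infty$ be the fundamental solution of $-\Delta$ on $\R^d$, equal to $-\frac1{2\pi}\log|x|$ if $d=2$ and to a multiple of $|x|^{2-d}$ otherwise. The \emph{Robin constant}
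\[R(\Gamma)=\lim_{x\to0}\big(G_\Gamma(x)-G_\infty(x)\big)\]
is a continuous function of $\Gamma$, and
\begin{equation}
R(L\Gamma)=R(\Gamma)+\frac{\log L}{2\pi}\quad(d=2),\qquad R(L\Gamma)=L^{2-d}R(\Gamma)\quad(d\ge3).
\label{eq:scaling}
\end{equation}

\begin{theomain}\label{th:one}
For each $d\ge2$ there are constants $c_d\in\R$ and $C>0$ such that, for every lattice $\Lambda\subset\R^d$ of covolume $1$,
\[
\esp\big[\wass_2^2(\hat\mu_n,\lambda)\big]=
\begin{dcases*}
\frac{\log n}{4\pi n}+\frac{c_2+R(\Lambda)}n+O\Big(\frac{(\log n)^C}{n^{3/2}}\Big)& when $d=2$,\\[2\jot]
\frac{c_d}{n^{2/d}}+\frac{R(\Lambda)}n+O\Big(\frac{(\log n)^C}{n^{1+1/d}}\Big)& when $d\ge3$.
\end{dcases*}
\]
The constant implied in the remainder may depend on $\Lambda$.
\end{theomain}

The second term is explicit.
\begin{itemize}
\item When $d\ge3$, $R(\Lambda)$ is the value at $s=1$ of the analytic continuation of $\zeta_\Lambda$. For instance $R(\Z^3)=-0.2257\ldots$ and $R(\Z^4)=-2\log2/\pi^2$.
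\item When $d=2$ and $\Lambda$ is similar to $\Z+\tau\Z$, Kronecker's limit formula gives $R(\Lambda)=-\frac1{2\pi}\log\big(2\pi\sqrt{\operatorname{Im}\tau}\,|\eta_{\mathrm D}(\tau)|^2\big)$, where $\eta_{\mathrm D}$ is Dedekind's function.
\end{itemize}

In dimension $2$, the leading term was established by Ambrosio, Stra and Trevisan \cite{AST}. The remainder was bounded by $\sqrt{\log n\log\log n}/n$ by Ambrosio and Glaudo \cite{AG}, and then by $\log\log n/n$ by Goldman, Huesmann and Otto \cite{GHO25}. To our knowledge even a bound $O(1/n)$ was open. For $d\ge3$, the existence of the leading constant is proved on the cube by Goldman and Trevisan \cite{GT}; see \cite{BB} for earlier results and \cite{HW} for the comparison of boundary conditions. We know of no earlier proof of a second term. Recent works determine the planar leading constants for other exponents \cite{AGGT} and study the fluctuations of the quadratic cost \cite{FM,Fen}. We use none of these results.

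\subsection{Two samples, in dimension two}

Let $\hat\nu_n$ be an independent copy of $\hat\mu_n$, with atoms $Y_k$. Then $n\wass_2^2(\hat\mu_n,\hat\nu_n)$ is the cost of the optimal matching of the two samples.

\begin{theomain}\label{th:two}
There are constants $c_*\in\R$ and $C>0$ such that, on every flat torus $\R^2/\Lambda$ of area $1$,
\[\esp\Big[\min_{\sigma\in\mathfrak S_n}\sum_{k=1}^n|X_k-Y_{\sigma(k)}|^2\Big]=\frac{\log n}{2\pi}+c_*+2R(\Lambda)+O\Big(\frac{(\log n)^C}{n^{1/12}}\Big).\]
\end{theomain}

This proves the planar conjecture of \cite{CLPS}, and that of \cite{BCC} for flat tori. We do not prove the two-sample expansion when $d\ge3$, we do not treat curved surfaces, and we have no closed formula for $c_d$ or $c_*$.

\subsection{The covering method}

It is convenient to rescale so that there is one point per unit volume. We thus work on $T=\R^d/\Gamma$, where $\Gamma=L\Lambda$ and $N=L^d$ is an integer, and $\lambda$ now has mass $N$. For measures $\mu,\nu$ of mass $N$, we set
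\[F(\mu,\nu)=\min_\pi\int|x-y|^2\dd\pi(x,y),\qquad F(\mu)=F(\mu,\lambda),\]
where $\pi$ ranges over the couplings of $\mu$ and $\nu$. We denote by $\wass_\infty(\mu,\nu)$ the least $a$ such that some coupling is supported in $\{|x-y|\le a\}$.

The usual way to compare two sizes is to cut a large box into smaller ones. The cuts change the cost by about $L^{d-1}$, and the term we look for has size $L^2$, so this cannot succeed when $d\ge3$. We use instead that a sample of $T$ lifts to a periodic configuration of any finite cover, with \emph{exactly} the same cost per point. We then replace the lifted points one at a time by independent points, as in Lindeberg's proof of the central limit theorem. Each step only involves the interaction between distant atoms, which is given by the following deterministic result.

\begin{theomain}\label{th:pair}
For every $\beta\ge1$ there is $C=C(d,\beta)$ such that the following holds for $N$ large enough, locally uniformly in $\Lambda$. Let $\mu_0$ be a sum of $N-2$ unit Dirac masses at distinct points of $T$, such that $\wass_\infty(\mu_0+\sigma,\lambda)\le(\log N)^\beta$ for all positive measures $\sigma$ of mass $2$. Set
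\[\Psi(x,y)=F(\mu_0+\delta_x+\delta_y)-2G_\Gamma(x-y).\]
If $x,x',y,y'$ are distinct points outside the support of $\mu_0$, and the distance $r$ between $\{x,x'\}$ and $\{y,y'\}$ is at least $(\log N)^C$, then
\[\big|\Psi(x,y)-\Psi(x',y)-\Psi(x,y')+\Psi(x',y')\big|\le(\log N)^C\,r^{1-d}.\]
\end{theomain}

For this we need to know that optimal plans only move points over short distances. The next statement is in the spirit of the large-scale regularity theory of Goldman, Huesmann and Otto \cite{GHO21}; we give a direct proof.

\begin{theomain}\label{th:sup}
Let $L\ge3$, $a\ge1$, and assume $\wass_\infty(\mu,\lambda)\le a$ and $\wass_\infty(\nu,\lambda)\le a$. Set $\ell=Ca\log L$, where $C$ is a suitable constant, locally bounded in $\Lambda$. Then every optimal plan for $F(\mu,\nu)$ is supported in $\{|x-y|\le\ell\}$, and the Kantorovich potentials are $2\ell$-Lipschitz.
\end{theomain}

\paragraph{Structure of the paper}
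Sections \ref{sec:sup}, \ref{sec:pair} and \ref{sec:one} prove Theorems \ref{th:sup}, \ref{th:pair} and \ref{th:one}, in this order. Section \ref{sec:two} proves Theorem \ref{th:two} and does not depend on Section \ref{sec:pair}.

We fix a compact set $\cK\subset\mathrm{SL}_d(\R)$ and call $\Gamma$ \emph{admissible} if $\Gamma=LM\Z^d$, with $M\in\cK$ and $N=L^d$ a large enough integer. We write $X\lesssim Y$ when $X\le CY$. We write $X\lessapprox Y$ when $X\le C(\log N)^{C'}Y$, and $X=\tO(Y)$ when $|X|\lessapprox Y$. Both constants may depend on $d$ (and on $\beta$ in Section \ref{sec:pair}), and $C$ may also depend on $\cK$. An event has \emph{overwhelming probability} if it fails with probability $O(N^{-p})$ for every $p$. All costs below are bounded by powers of $N$, so such failures are negligible in expectations.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Short displacements}\label{sec:sup}

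\subsection{Green function and potentials}

For $x,y\in T$, we let $x-y$ stand for a shortest vector from $y$ to $x$. Fix a smooth radial probability density $\eta$ supported in the unit ball, and set $\eta_s=s^{-d}\eta(\cdot/s)$, $G=G_\Gamma$ and $G_s=G*\eta_s$. We shall use the standard bounds
\begin{equation}
|\nabla^jG(x)|\lesssim|x|^{2-d-j},\qquad|\nabla^jG_s(x)|\lesssim(s+|x|)^{2-d-j}\qquad(1\le j\le3,\ s>0).
\label{eq:green}
\end{equation}
(For $s\ge L$, the second one follows from the decay of the Fourier transform of $\eta$.)

By \emph{Kantorovich potentials} for $F(\mu,\nu)$ we mean functions such that
\[\psi(y)=\min_x\big(|x-y|^2-\phi(x)\big),\qquad\phi(x)=\min_y\big(|x-y|^2-\psi(y)\big)\]
and $F(\mu,\nu)=\mu(\phi)+\nu(\psi)$. They exist, and $\phi(x)+\psi(y)=|x-y|^2$ on the support of every optimal plan \cite{Vil}. For all $\mu',\nu'$ of mass $N$ they give
\begin{equation}
F(\mu',\nu')\ge F(\mu,\nu)+(\mu'-\mu)(\phi)+(\nu'-\nu)(\psi).
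\label{eq:subgradient}
\end{equation}

We also recall that for a convex function $v$ on $\R^d$, concentric balls $B_\rho\subset B_{2\rho}$ and $p\in\R^d$,
\begin{equation}
\sup_{\xi\in\partial v(B_\rho)}|\xi-p|\lesssim\rho^{-d}\int_{B_{2\rho}}|\nabla v-p|,
\qquad\diam\partial v(B_\rho)\lesssim\rho^{1-d}\,\Delta v(B_{2\rho}).
\label{eq:convex}
\end{equation}
The first inequality is the interior gradient bound for convex functions \cite[\S6.3]{EG} combined with Poincar\'e's inequality. The second follows by applying Poincar\'e's inequality to $\nabla v$, since the measure $\Delta v$ dominates $\nabla^2v$.

\subsection{Proof of Theorem \ref{th:sup}}

We lift all objects to periodic ones on $\R^d$. Set $w=-\psi/2$ and let $D$ be its Lipschitz constant. The function $v=w+|\cdot|^2/2$ is convex, and $x\in\partial v(y)$ for all $(x,y)$ in the support of the lifted optimal plan. For such pairs we therefore have
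\begin{equation}
|x-y|\le D\qquad\text{and}\qquad w(x)-w(y)\ge\tfrac12|x-y|^2.
\label{eq:support}
\end{equation}
Since $\mu$ and $\nu$ play symmetric roles, it suffices to prove $D\lesssim a\log L$. We may assume $D>0$.

Glue the plan to a coupling of $\nu$ and $\lambda$. This gives a periodic measure $\pi$ on triples $(x,y,y')$, with marginals $\mu,\nu,\lambda$ and with $|y-y'|\le a$. By \eqref{eq:convex},
\[|x-y-\nabla w(y')|\lesssim a+a^{1-d}\Delta v(B_{2a}(y')).\]
If $B$ is a ball of radius $\rho\ge\max(a,D)$, then $\Delta v(3B)\lesssim\rho^d+D\rho^{d-1}\lesssim\rho^d$. Hence
\begin{equation}
\int_{y'\in B}|x-y-\nabla w(y')|\dd\pi\lesssim a\rho^d,
\qquad\Big|\int_{y'\in B}|x-y|^2\dd\pi-\int_B|\nabla w|^2\Big|\lesssim aD\rho^d.
\label{eq:transfer}
\end{equation}

\paragraph{Choice of a scale}
Let $\theta$ be a small constant to be chosen at the end; until then the implied constants do not depend on it. The function
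\[A(t)=\sup_z\Big(t^{-d}\int_{B_t(z)}|\nabla w|^2\Big)^{1/2}\]
is continuous, and bounded away from $0$ and $\infty$. We can thus choose $t$ such that $A:=A(t)=\theta^{d+2}t$, and we set $s=\theta t$. Applying \eqref{eq:convex} with $\rho=\theta^2t$ and with $p$ the center of the ball, we get $D\lesssim\rho+(t/\rho)^{d/2}A=2\theta^2t$. Thus $D\le s$ for small $\theta$.

It is now enough to show that $a\log L>\theta^{d+3}A$. Assume the opposite. Then
\begin{equation}
a\le s,\qquad a\log L\le\theta A,\qquad aD\le\theta A^2.
\label{eq:absurd}
\end{equation}

\paragraph{Linearization}
Fix $z$ and let $g=(\partial_kG_s)(z-\cdot)$, so that $\int_T\nabla g\cdot\nabla w=\partial_k(w*\eta_s)(z)$. By \eqref{eq:green}, for $\pi$-almost all triples,
\[\big|g(x)-g(y)-\nabla g(y')\cdot\nabla w(y')\big|\lesssim\frac{|x-y-\nabla w(y')|}{(s+|y'-z|)^d}+\frac{|x-y|^2+aD}{(s+|y'-z|)^{d+1}},\]
where $|y'-z|$ is the distance in $T$. We integrate over one period, which we cover by balls of radius $s$. On each of them \eqref{eq:transfer} applies, and in particular $\int|x-y|^2\dd\pi\lesssim\theta^{-d}A^2s^d$. The right-hand side therefore has integral $\lesssim a\log L+\theta^{-d}A^2/s$. The hypothesis and \eqref{eq:green} also give $|\mu(g)-\nu(g)|\lesssim a\log L$. Since $\theta^{-d}A^2/s=\theta A$, we obtain
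\[\lVert\nabla(w*\eta_s)\rVert_\infty\lesssim\theta A.\]

\paragraph{Energy estimate}
All balls are now centered at $z$. Set $\bar w=w-w*\eta_s(z)$. The last bound and $\lVert w-w*\eta_s\rVert_{L^2(B_{4t})}\le s\lVert\nabla w\rVert_{L^2(B_{5t})}$ give
\[\lVert\bar w\rVert_{L^2(B_{4t})}\lesssim\theta At^{1+d/2}.\]
Let $\chi\ge0$ be $1/t$-Lipschitz, equal to $1$ on $B_{2t}$ and to $0$ outside $B_{3t}$. By \eqref{eq:support},
\begin{align*}
\frac12\int_{y'\in B_t}|x-y|^2\dd\pi&\le\int\chi(x)\big(\bar w(x)-\bar w(y)\big)\dd\pi\\
&=(\mu-\nu)(\chi\bar w)+\int\big(\chi(y)-\chi(x)\big)\bar w(y)\dd\pi.
\end{align*}
The first term is $\lesssim aDt^d$, because $\chi\bar w$ has Lipschitz constant $\lesssim D$. The second is at most
\[\frac1t\int_{y'\in B_{4t}}|x-y|\,\big(|\bar w(y')|+aD\big)\dd\pi\lesssim\theta A^2t^d\]
by the Cauchy--Schwarz inequality, \eqref{eq:transfer} and \eqref{eq:absurd}. Using \eqref{eq:transfer} once more and taking the supremum over $z$, we get $A^2\lesssim\theta A^2$. For small $\theta$ this is a contradiction.\qed

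\subsection{Random measures}

To check the hypothesis of Theorem \ref{th:sup} we use Moser's flow, as in \cite{AST}.

\begin{lemm}\label{lem:flat}
\textup{(i)} If $\mu$ has mass $N$, $\mu*\eta_a\ge1/2$ and $|\nabla G_a*\mu|\le a$, then $\wass_\infty(\mu,\lambda)\le3a$.

\textup{(ii)} Let $q\ge1$ and $q(\log N)^2\le a\le\sqrt L$. Let $\mu$, of mass $N$, be a sum of independent random measures of mass at most $q$ each. Assume that $\esp[\mu]$ has a density $\rho$ with $|\rho-1|\le1/4$ and $|\nabla G*\rho|\le a/2$. Then, with overwhelming probability, $\wass_\infty(\mu',\lambda)\le3a$ for every measure $\mu'$ obtained from $\mu$ by relocating a mass at most $q$.
\end{lemm}

\begin{proof}
(i) We have $\wass_\infty(\mu,\mu*\eta_a)\le a$. Set $\rho_\tau=(1-\tau)\mu*\eta_a+\tau$. The flow of $-(\nabla G_a*\mu)/\rho_\tau$ carries $\rho_0$ to $\rho_1=1$ in unit time, at speed at most $2a$.

(ii) For a bounded function $f$, the variance of $\mu(f)$ is at most $2q\lVert f\rVert_2^2$. By Bernstein's inequality, outside an event of probability $2e^{-(\log N)^2}$ we have
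\begin{equation}
\Big|\mu'(f)-\int f\rho\Big|\lesssim\sqrt a\,\lVert f\rVert_2+a\lVert f\rVert_\infty
\label{eq:bernstein}
\end{equation}
for all $\mu'$ as in the statement. The right-hand side is $\lesssim a^{-1/2}$ for $f=\eta_a(z-\cdot)$, and $\lesssim\sqrt{a\log N}\le a^{3/4}$ for $f=\partial_kG_a(z-\cdot)$. In both cases the left-hand side is a $CN$-Lipschitz function of $z$. A union bound over an $N^{-2}$-net thus shows that (i) applies to $\mu'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Laguerre cells and the interaction of two atoms}\label{sec:pair}

In this section we prove Theorem \ref{th:pair}. We consider the measures
\[\mu_{\alpha,\gamma}=\mu_0+\alpha\delta_x+(1-\alpha)\delta_{x'}+\gamma\delta_y+(1-\gamma)\delta_{y'}\qquad(0<\alpha,\gamma<1).\]
The conclusion of Theorem \ref{th:sup} holds for all pairs $(\mu_{\alpha,\gamma},\lambda)$ with $\ell=(\log N)^{\beta+2}$. All estimates will be uniform in $\alpha$ and $\gamma$.

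\subsection{The Hessian of the cost}

Write $\mu_{\alpha,\gamma}=\sum m_i\delta_{x_i}$, and call the $x_i$ \emph{sites}. The optimal plan couples $x_i$ with its Laguerre cell
\[V_i=\big\{z:|z-x_i|^2-\phi_i\le|z-x_j|^2-\phi_j\text{ for all }j\big\},\qquad\phi_i=\phi(x_i).\]
This cell is a convex polytope of volume $m_i$, contained in $B_\ell(x_i)$. We join $i$ and $j$ by an edge when $V_i$ and $V_j$ share a face of area $\sigma_{ij}>0$. We then set $l_{ij}=|x_i-x_j|\le2\ell$ and $c_{ij}=\sigma_{ij}/l_{ij}$. The unit normal to this face pointing out of $V_i$ is $n_{ij}=(x_j-x_i)/l_{ij}$. The graph is connected, and its Laplacian is
\[(\cL f)_i=\sum_jc_{ij}(f_i-f_j).\]

It is classical that the map $(\phi_i)\mapsto(\lambda(V_i))$ is $C^1$ where all cells have positive volume, with differential $\cL/2$ (see \cite{KMT}). Indeed, increasing $\phi_i-\phi_j$ moves the common face at speed $1/(2l_{ij})$. Moreover the areas $\sigma_{ij}$ vary continuously unless two of the hyperplanes defining a cell coincide, and this would force three sites to be aligned and the middle one to have a cell of volume zero.

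By the inverse function theorem, $(\phi_i)$ modulo constants is locally a $C^1$ function of the masses, and by \eqref{eq:subgradient} it is the gradient of $F$. The Hessian of $F$ with respect to the masses is thus $2\cL^{-1}$, and
\begin{equation}
\partial_\alpha\partial_\gamma F(\mu_{\alpha,\gamma})=2(h_y-h_{y'}),\qquad\text{where }\cL h=\mathbf 1_x-\mathbf 1_{x'}.
\label{eq:hessian}
\end{equation}
We regard $h$ as the function on $T$ equal to $h_i$ on $V_i$, normalized by $\int h=0$. We have to compare it with $U=G(\cdot-x)-G(\cdot-x')$.

\subsection{Estimates on the graph}

We introduce two scales and a weight:
\[t=\ell^{(d+1)^2+1},\qquad s=t/\ell^d,\qquad r(z)=\operatorname{dist}(z,\{x,x'\}),\qquad\omega(z)=(t+r(z))^{1-d}.\]
Splitting the integrals according to whether $r(z')\ge r(z)/2$ or not, we get
\begin{equation}
\int_T\frac{\omega(z')\dd z'}{(t+|z-z'|)^{d+1}}\lesssim\frac{\omega(z)}t,
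\qquad\int_T\frac{\omega(z')\dd z'}{(t+|z-z'|)^d}\lesssim\omega(z)\log N.
\label{eq:weight}
\end{equation}
For a ball $B$, define the energy and the variation of $h$ by
\[\cE(B)=\sum c_{ij}(h_i-h_j)^2,\qquad\cV(B)=\sum\sigma_{ij}|h_i-h_j|,\]
where the sums run over the edges with an endpoint in $B$. A ball of radius $t$ contains $O(t^d)$ sites. Since $V_i$ is convex and contained in a ball of radius $\ell$, we have $\sum_j\sigma_{ij}l_{ij}\lesssim\ell^d$. The Cauchy--Schwarz inequality then gives
\begin{equation}
\cV(B_t(z))\lesssim(\ell t)^{d/2}\,\cE(B_t(z))^{1/2}.
\label{eq:VE}
\end{equation}

The next lemma adapts two standard tools of the finite volume method, the consistency of fluxes and the estimate on translates \cite{EGH}. See \cite{BG} for a probabilistic use of this method.

\begin{lemm}\label{lem:volumes}
For $\ell\le\rho\le t$, $z\in T$ and $k\in\{0,1\}$,
\begin{align}
\big|\nabla^k\big((h-U)*\eta_\rho\big)(z)\big|&\lesssim\ell\sum_{\text{edges }ij}\frac{\sigma_{ij}|h_i-h_j|}{(\rho+|x_i-z|)^{d+k}},\label{eq:consistency}\\
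\int_{B_{3t}(z)}|h-h*\eta_\rho|^2&\lesssim\rho^2\,\cE(B_{5t}(z)).\label{eq:poincare}
\end{align}
\end{lemm}

\begin{proof}
For a smooth function $g$, the divergence theorem in each cell and the equation for $h$ give respectively
\begin{align*}
-\int_Th\,\Delta g&=\sum_{ij}(h_j-h_i)\int_{V_i\cap V_j}\nabla g\cdot n_{ij},\\
g(x)-g(x')&=\sum_{ij}(h_j-h_i)\,\sigma_{ij}\,\frac{g(x_j)-g(x_i)}{l_{ij}}.
\end{align*}
The last quotient is the average of $\nabla g\cdot n_{ij}$ on the segment $[x_i,x_j]$. The two lines therefore differ by $\lesssim\ell\sum\sigma_{ij}|h_i-h_j|\sup_{B_{2\ell}(x_i)}|\nabla^2g|$. Taking for $g$ the components of $(\nabla^kG_\rho)(z-\cdot)$ proves \eqref{eq:consistency}.

Let $e$ be a unit vector and $0<\tau\le\rho$. For almost every $z'$, the segment $[z',z'+\tau e]$ passes from cell to cell through faces, and $n_{ij}\cdot e>0$ when it passes from $V_i$ to $V_j$. The sum of $l_{ij}\,n_{ij}\cdot e=(x_j-x_i)\cdot e$ over these faces telescopes, and is at most $\tau+2\ell$. Hence
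\[|h(z'+\tau e)-h(z')|^2\le(\tau+2\ell)\sum_{\text{crossed faces}}\frac{(h_i-h_j)^2}{l_{ij}\,n_{ij}\cdot e}.\]
A given face is crossed for a set of $z'$ of volume $\tau\sigma_{ij}\,n_{ij}\cdot e$. Integrating over $z'\in B_{3t}(z)$, and then averaging over $\tau e$ with density $\eta_\rho$, yields \eqref{eq:poincare}.
\end{proof}

\begin{lemm}\label{lem:harmonic}
Assume $r(z)\ge5t$. Then, for every $c\in\R$,
\begin{align}
\max_{x_i,x_j\in B_{2t}(z)}|h_i-h_j|&\lesssim t\,\cV(B_{4t}(z)),\label{eq:osc}\\
\cE(B_t(z))\lesssim\frac{\ell^d}{t^2}\sum_{x_i\in B_{2t}(z)}(h_i-c)^2&\lesssim\frac{\ell^d}{t^2}\int_{B_{3t}(z)}(h-c)^2.\label{eq:caccioppoli}
\end{align}
\end{lemm}

\begin{proof}
All sites in $B_{3t}(z)$ have cells of volume $1$, except possibly $y$ and $y'$. Since $\cL h$ vanishes at these two sites, the maximum principle shows that the value of $h$ at either of them lies between its values at sites other than $y,y'$ within distance $4\ell$. So, for $p\in\{1,2\}$,
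\[\sum_{x_i\in B_{2t}(z)}|h_i-c|^p\le3\int_{B_{3t}(z)}|h-c|^p.\]
With $p=1$, Poincar\'e's inequality for functions of bounded variation gives \eqref{eq:osc}. With $p=2$ we get the second half of \eqref{eq:caccioppoli}.

Let $\chi$ be $2/t$-Lipschitz, equal to $1$ on $B_{t+2\ell}(z)$ and to $0$ outside $B_{2t-2\ell}(z)$. Put $\chi_i=\chi(x_i)$ and $f=h-c$. Since $\sum_i\chi_i^2f_i(\cL f)_i=0$, we have
\[\sum_{ij}c_{ij}(\chi_if_i-\chi_jf_j)^2=\sum_{ij}c_{ij}(\chi_i-\chi_j)^2f_if_j.\]
The first half of \eqref{eq:caccioppoli} follows, because $c_{ij}(\chi_i-\chi_j)^2\le4\sigma_{ij}l_{ij}/t^2$.
\end{proof}

We can now show that $h$ varies no faster than $U$, up to logarithms. This is a large-scale Lipschitz estimate of the kind introduced in homogenization by Avellaneda and Lin \cite{AL}.

\begin{lemm}\label{lem:lipschitz}
For all $z\in T$ we have $\cV(B_t(z))\lessapprox\omega(z)$.
\end{lemm}

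\begin{proof}
We start with a crude bound. If $h_i>h_j$, summing $\cL h$ over the sites where $h\ge h_i$ shows that $c_{ij}(h_i-h_j)\le1$. Hence $\sigma_{ij}|h_i-h_j|\le2\ell$ on every edge, and $\cV(B_{4t}(z))\lessapprox1$ for all $z$. By Lemma \ref{lem:harmonic}, $\cE(B_t(z))\lessapprox1$ whenever $r(z)\ge5t$. Now set
\[K(z)=\frac{\cE(B_t(z))^{1/2}}{t^{d/2}\,\omega(z)},\qquad K=\sup_{r(z)\ge5t}K(z)<\infty.\]
The crude bound provides $K_0\lessapprox1$ such that $K(z)\le K_0$ when $5t\le r(z)\le15t$, and $\cV(B_t(z))\le K_0t^d\omega(z)$ when $r(z)\le5t$. By \eqref{eq:VE} it suffices to prove $K\lessapprox1$, so we assume $K>K_0$. Then
\[\cV(B_t(z))\lesssim\ell^{d/2}Kt^d\omega(z)\qquad\text{for all }z\in T.\]

Let $r(z)\ge15t$. We apply \eqref{eq:consistency} with $k=1$ and $\rho=s$, and replace $s$ by $t$ in the denominators at the price of a factor $(t/s)^{d+1}$. With \eqref{eq:weight} and \eqref{eq:green}, this gives
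\[\sup_{B_{3t}(z)}|\nabla(h*\eta_s)|\lesssim\omega(z)\Big(1+\ell^{1+d/2}\Big(\frac ts\Big)^{d+1}\frac Kt\Big).\]
Covering $B_{5t}(z)$ by balls of radius $t$, we also have $\cE(B_{5t}(z))^{1/2}\lesssim Kt^{d/2}\omega(z)$. Take $c=h*\eta_s(z)$ in \eqref{eq:caccioppoli}, write $h-c=(h-h*\eta_s)+(h*\eta_s-c)$ and use \eqref{eq:poincare}. We obtain
\[K(z)\lesssim\ell^{d/2}\Big(\frac stK+1+\ell^{1+d/2}\Big(\frac ts\Big)^{d+1}\frac Kt\Big)\lesssim\ell^{d/2}+\frac K\ell,\]
by the choice of $s$ and $t$. Since $K>K_0$, the supremum of the left-hand side over $r(z)\ge15t$ is $K$. As $\ell$ is large, $K\lesssim\ell^{d/2}$.
\end{proof}

\subsection{Conclusion of the proof}

Assume $r(y)\ge5t$. We claim that each of the differences
\[h_y-h*\eta_t(y),\qquad h*\eta_t(y)-U*\eta_t(y),\qquad U*\eta_t(y)-U(y)\]
is $\tO(\omega(y))$. For the first, combine Lemma \ref{lem:lipschitz} with \eqref{eq:osc}. For the second, combine it with \eqref{eq:consistency} for $k=0$ and with \eqref{eq:weight}. For the third, use \eqref{eq:green}. The same holds at $y'$, so \eqref{eq:hessian} becomes
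\[\partial_\alpha\partial_\gamma F(\mu_{\alpha,\gamma})=2\big(U(y)-U(y')\big)+\tO(r^{1-d}).\]
The function $F(\mu_{\alpha,\gamma})$ is continuous on the closed square $[0,1]^2$. Integrating over it proves Theorem \ref{th:pair}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite covers and the one-sample expansion}\label{sec:one}

For a lattice $\Gamma$ of integer covolume $N$, let $\mu$ be the sum of the Dirac masses at $N$ independent uniform points of $\R^d/\Gamma$, and set
\[H_1(\Gamma)=\frac1N\esp[F(\mu)]-R(\Gamma).\]
If $\Gamma=n^{1/d}\Lambda$, the first term is $n^{2/d}\esp[\wass_2^2(\hat\mu_n,\lambda)]$. By \eqref{eq:scaling}, Theorem \ref{th:one} therefore amounts to $H_1(\Gamma)=c_d+\tO(L^{1-d})$.

\subsection{From periodic points to independent points}

\begin{prop}\label{prop:cover}
Let $\Gamma'\subset\Gamma$ be admissible lattices, where $\Gamma$ has covolume $N=L^d$ and $\Gamma'$ has index $q\le(\log N)^{6d}$. Then
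\[|H_1(\Gamma)-H_1(\Gamma')|\lessapprox L^{1-d}.\]
\end{prop}

\begin{proof}
We work on $T'=\R^d/\Gamma'$ and write $G=G_{\Gamma'}$. Let $z_1,\dots,z_q\in T'$ be the elements of $\Gamma/\Gamma'$. The definition of the Green function gives $G_\Gamma=\sum_kG(\cdot+z_k)$, whence
\begin{equation}
2\sum_{k<j}G(z_j-z_k)=q\big(R(\Gamma)-R(\Gamma')\big).
\label{eq:robin}
\end{equation}

Let $X_1,\dots,X_N$ be independent and uniform on $T'$. The $qN$ points $X_i+z_k$ form the lift of a uniform sample of $T$. Their cost is exactly $q$ times the cost of that sample, since plans can be both lifted and projected. For $i=1,\dots,N$, and for each $i$ for $j=q,q-1,\dots,2$, we replace $X_i+z_j$ by a new independent uniform point. We end with a uniform sample of $T'$.

Consider the step $(i,j)$. Write $X=X_i$ and let $X'$ be an independent copy of $X$. Set
\[y=X+z_j,\quad y'=X'+z_j,\quad\sigma=\sum_{k<j}\delta_{X+z_k},\quad\sigma'=\sum_{k<j}\delta_{X'+z_k}.\]
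Before the step the configuration is $\xi+\sigma+\delta_y$, where $\xi$ is independent of $(X,X')$. After it, the configuration is $\xi+\sigma+\delta_{y'}$. Since $X$ and $X'$ can be exchanged, the decrease $\Delta_{ij}$ of the expected cost satisfies
\begin{multline*}
2\Delta_{ij}=\esp\big[F(\xi+\sigma+\delta_y)-F(\xi+\sigma'+\delta_y)\\
-F(\xi+\sigma+\delta_{y'})+F(\xi+\sigma'+\delta_{y'})\big].
\end{multline*}
We pass from $\sigma$ to $\sigma'$ one atom at a time. The bracket becomes a sum over $k<j$ of second differences of $F$, as in Theorem \ref{th:pair}, with $x=X+z_k$ and $x'=X'+z_k$. Almost surely all points involved are distinct.

The configuration is a sum of independent groups of at most $q$ points, and its expectation is $\lambda$. By Lemma \ref{lem:flat}, with overwhelming probability $\xi$ has the following property: adding to it any measure of mass $j$ gives a measure at $\wass_\infty$-distance at most $(\log N)^{6d+3}$ from $\lambda$. We condition on such a $\xi$ and average over $X,X'$.

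The distance $r$ of Theorem \ref{th:pair} is the least of $|z_j-z_k|\gtrsim L$ and of the two numbers $|X-X'\pm(z_j-z_k)|$. Thus $\esp[r^{1-d}]\lesssim L^{1-d}$. The event that $r$ is too small for the theorem to apply has probability $\tO(1/N)$. On this event the second difference of $F$ is $\tO(L)$, by \eqref{eq:subgradient} and Theorem \ref{th:sup}. The second difference of $G$ has integral $\tO(1/N)$ on it, as $G$ is locally integrable. Altogether, the expected second difference of $\Psi$ is $\tO(L^{1-d})$.

Finally, $G$ has mean zero, so
\[\esp\big[G(x-y)-G(x'-y)-G(x-y')+G(x'-y')\big]=2G(z_j-z_k).\]
It follows that $\Delta_{ij}=2\sum_{k<j}G(z_j-z_k)+\tO(L^{1-d})$. We sum over $(i,j)$, divide by $qN$ and use \eqref{eq:robin}.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:conclusion}

Apply Proposition \ref{prop:cover} to the pairs $2^{k+1}\Gamma\subset2^k\Gamma$ and sum over $k$. This shows that $c(\Gamma)=\lim_kH_1(2^k\Gamma)$ exists for every lattice of integer covolume, and that for admissible $\Gamma$,
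\[H_1(\Gamma)=c(\Gamma)+\tO(L^{1-d}).\]
It remains to prove that $c(\Gamma)$ does not depend on $\Gamma$. For this we may enlarge $\cK$ as needed.

If $\Gamma'$ is a sublattice of $\Gamma$, the proposition applied to $2^k\Gamma'\subset2^k\Gamma$ gives $c(\Gamma')=c(\Gamma)$. Two lattices of integer covolumes have sublattices of a common covolume, so it is enough to compare lattices of the same covolume. Since $\mathrm{SL}_d(\R)$ is generated by elementary matrices, we are reduced to proving $c(\Gamma_\tau)=c(\Gamma_0)$ for all $\tau\in\R$, where $\Gamma_\tau$ has a basis $(b_1+\tau b_2,b_2,\dots,b_d)$.

For large $k$, let $m=k^5$ and choose $\tau'\in\frac1m\Z$ with $|\tau-\tau'|\le1/m$. The lattice $m\Gamma_0$ has index $m^d$ in both $\Gamma_0$ and $\Gamma_{\tau'}$. Two applications of the proposition give
\[H_1(2^k\Gamma_0)-H_1(2^k\Gamma_{\tau'})\to0.\]
Next, $\Gamma_{\tau'}$ is the image of $\Gamma_\tau$ by a volume-preserving linear map which distorts lengths by a factor $1+O(1/m)$. By Lemma \ref{lem:flat}, the expected cost per point for $2^k\Gamma_\tau$ is $O(k^4)$. It thus differs by $O(1/k)$ from the one for $2^k\Gamma_{\tau'}$. The difference of the two Robin constants tends to $0$, by \eqref{eq:scaling} and continuity. Hence $H_1(2^k\Gamma_\tau)-H_1(2^k\Gamma_{\tau'})\to0$, and Theorem \ref{th:one} is proved.\qed

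%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two samples in the plane}\label{sec:two}

We now take $d=2$. With $\mu$ as in Section \ref{sec:one} and $\nu$ an independent copy, set
\[H_2(\Gamma)=\frac1N\esp[F(\mu,\nu)]-2R(\Gamma).\]

\begin{prop}\label{prop:cover2}
Under the assumptions of Proposition \ref{prop:cover},
\[|H_2(\Gamma)-H_2(\Gamma')|\lessapprox L^{-1/6}.\]
\end{prop}

Given this, Section \ref{sec:conclusion} applies without change and yields $H_2(\Gamma)=c_*+\tO(L^{-1/6})$, which is Theorem \ref{th:two}.

When both measures are atomic, the cost is piecewise linear in the masses and the method of Section \ref{sec:pair} is not available. We use instead that displacing one sample relative to the other hardly changes their joint law at small scales.

We work on $T'=\R^2/\Gamma'$, with $G=G_{\Gamma'}$, while $N$ and $L$ keep referring to $\Gamma$. We shall show that $H_2(\Gamma')$ is within $\tO(L^{-1/6})$ of a number that does not depend on $\Gamma'$. This suffices, since $\Gamma'=\Gamma$ is allowed.

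\subsection{Conditioning on a coarse profile}

Let $\cD=LM[0,1)^2$ be the fundamental parallelogram of $\Gamma$, so that $T'$ is tiled by $q$ copies of $\cD$. Cut each copy into $\lceil L^{1/3}\rceil^2$ equal parallelograms homothetic to $\cD$, called \emph{boxes}. Their area is $r^2$, where $r=L/\lceil L^{1/3}\rceil$ is of order $L^{2/3}$.

A \emph{profile} is a density $\rho$ on $T'$, of mass $qN$, which is constant on each box and gives it an integer mass. We let $\mu_\rho$ be the random measure obtained by placing that number of independent uniform points in each box. For two profiles we set
\[f(\rho,\sigma)=\esp[F(\mu_\rho,\nu_\sigma)],\qquad\lVert\rho-\sigma\rVert_{-1}^2=\int|\nabla G*(\rho-\sigma)|^2,\]
where $\nu_\sigma$ has the law of $\mu_\sigma$ and is independent of $\mu_\rho$. A uniform sample determines a profile $\rho$ by its number of points in each box, and conditionally on $\rho$ it has the law of $\mu_\rho$.

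We say that $\rho$ is \emph{$b$-tame} if $|\rho-1|\le b/r$ and $|\nabla G*\rho|\le b$, and we fix $b=(\log N)^3$. Note that \eqref{eq:green} gives
\begin{equation}
\int_{T'}|\nabla G(x-z)-\nabla G(y-z)|\dd z\lesssim|x-y|\log\Big(2+\frac{qL}{|x-y|}\Big).
\label{eq:loglip}
\end{equation}
We record three facts.
\begin{itemize}
\item The profile of a uniform sample is $b$-tame with overwhelming probability. To see this, apply \eqref{eq:bernstein} with $a=(\log qN)^2$ to the indicators of the boxes, and to the functions obtained by averaging $\partial_kG(z-\cdot)$ on each box. The latter have $L^2$ norm $\lesssim\sqrt{\log N}$ and uniform norm $\lesssim1/r$. By \eqref{eq:loglip}, it is enough to take $z$ in a net of polynomial size.

\item If $\rho$ is $2b$-tame, Lemma \ref{lem:flat} gives $\wass_\infty(\rho,\lambda)\le6b$ and, with overwhelming probability, $\wass_\infty(\mu_\rho,\lambda)\le12b$. The conclusion of Theorem \ref{th:sup} holds for all such measures with $\ell=(\log N)^5$.

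\item If $\rho$ and $\sigma$ are $2b$-tame, then with overwhelming probability
\begin{equation}
F(\mu_\rho,\nu_\sigma)=f(\rho,\sigma)+\tO(L^{5/3}).
\label{eq:concentration}
\end{equation}
Indeed, on the set of configurations just described, \eqref{eq:subgradient} shows that $F$ is $2\ell$-Lipschitz for the sum of the displacements of the points. Extend it to all configurations with the same Lipschitz constant. Each point ranges over a set of diameter $O(r)$, so by McDiarmid's inequality (see \cite[\S5]{Klo}) the extension is within $\tO(r\sqrt N)$ of its mean with overwhelming probability. This mean is $f(\rho,\sigma)+O(1)$.
\end{itemize}

The next lemma says that the profiles enter the expected cost only through the $\dot H^{-1}$ norm of their difference.

\begin{lemm}\label{lem:profile}
As $\rho,\sigma$ range over the $2b$-tame profiles, $f(\rho,\sigma)-\lVert\rho-\sigma\rVert_{-1}^2$ varies by $\tO(L^{5/3})$.
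\end{lemm}

\begin{proof}
Since $N/\sqrt r$ is of order $L^{5/3}$, it suffices by symmetry to prove that, for $2b$-tame $\rho,\rho',\sigma$,
\begin{equation}
f(\rho',\sigma)\le f(\rho,\sigma)+\lVert\rho'-\sigma\rVert_{-1}^2-\lVert\rho-\sigma\rVert_{-1}^2+\tO(N/\sqrt r).
\label{eq:goal}
\end{equation}
Set $u=G*(\rho'-\rho)$. Then $|\nabla u|\le4b$, and \eqref{eq:loglip} gives
\begin{equation}
u(y)-u(x)=\nabla u(x)\cdot(y-x)+\tO(1/r)\qquad\text{when }|x-y|\le\ell.
\label{eq:taylor}
\end{equation}

\emph{Moving the first sample.} Let $S$ be the optimal map from $\rho$ to $\rho'$. It exists and is invertible almost everywhere \cite{CE}, and $|Sx-x|\le\ell$. The Benamou--Brenier formula \cite{Vil}, applied to the linear interpolation between $\rho$ and $\rho'$ with flux $\nabla u$, gives
\[\int|Sx-x|^2\rho\le\frac1{1-2b/r}\int|\nabla u|^2=\int|\nabla u|^2+\tO(N/r).\]
By \eqref{eq:taylor}, $\int\nabla u\cdot(Sx-x)\,\rho=\int u\,(\rho'-\rho)+\tO(N/r)$, and $\int u\,(\rho'-\rho)=\int|\nabla u|^2$. Expanding the square, we get $\int|Sx-x-\nabla u|^2\rho\lessapprox N/r$, whence
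\[\int|Sx-x-\nabla u|\,\rho\lessapprox N/\sqrt r.\]
If $\pi$ is an optimal plan for $F(\mu_\rho,\nu_\sigma)$, then
\[F(S_*\mu_\rho,\nu_\sigma)\le F(\mu_\rho,\nu_\sigma)+2\int(x-y)\cdot(Sx-x)\dd\pi+\int|Sx-x|^2\dd\mu_\rho.\]
In the middle integral we replace $Sx-x$ by $\nabla u(x)$, and then $(x-y)\cdot\nabla u(x)$ by $u(x)-u(y)$. With overwhelming probability $|x-y|\le\ell$ on the support of $\pi$, so the expected error is $\tO(N/\sqrt r)$. Therefore
\[\esp[F(S_*\mu_\rho,\nu_\sigma)]\le f(\rho,\sigma)+2\int u\,(\rho-\sigma)+\int|\nabla u|^2+\tO(N/\sqrt r),\]
which is the right-hand side of \eqref{eq:goal}.

\emph{Restoring the boxes.} By \eqref{eq:subgradient} and Theorem \ref{th:sup}, it remains to couple $S_*\mu_\rho$ and $\mu_{\rho'}$, independently of $\nu_\sigma$, so that
\begin{equation}
\esp\Big[\sup_{g\ 1\text{-Lipschitz}}(S_*\mu_\rho-\mu_{\rho'})(g)\Big]\lessapprox N/\sqrt r.
\label{eq:coupling}
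\end{equation}
Consider the sets $P=S(Q)\cap Q'$ of positive measure, where $Q$ and $Q'$ are boxes. They partition $T'$ up to a null set, and there are at most $9qN/r^2$ of them. Let $n_P$ and $n'_P$ be the numbers of points of $S_*\mu_\rho$ and of $\mu_{\rho'}$ in $P$. Both are binomial with mean $\int_P\rho'$. Both have variance $\lesssim r\ell$, because $S(Q)$ and $Q$ differ only within distance $\ell$ of $\partial Q$.

Given these numbers, in both processes the points of $P$ are independent with density proportional to $\rho'\mathbf 1_P$. We can thus couple the processes so that they share $\min(n_P,n'_P)$ points in each $P$. Choose a point $x_P$ in each $P$. For a $1$-Lipschitz $g$,
\[(S_*\mu_\rho-\mu_{\rho'})(g)=\sum_P(n_P-n'_P)\,g(x_P)+O\Big(r\sum_P|n_P-n'_P|\Big).\]
The deviations $n_P-\esp[n_P]$ sum to zero over each $S(Q)$, and the deviations $n'_P-\esp[n'_P]$ sum to zero over each $Q'$. As $g$ varies by $O(r)$ on these sets, the whole expression is
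\[\lesssim r\sum_P\big(|n_P-\esp[n_P]|+|n'_P-\esp[n'_P]|\big).\]
This bound does not depend on $g$, and its expectation is $\lessapprox r\cdot(N/r^2)\cdot\sqrt r$. This proves \eqref{eq:coupling}.
\end{proof}

\subsection{Equal profiles give small potentials}

Theorem \ref{th:sup} bounds the oscillation of the potentials by $\tO(L)$. When the two profiles agree we gain a power of $L$.

\begin{lemm}\label{lem:potential}
Let $\rho$ be $b$-tame. With overwhelming probability, $F(\mu_\rho,\nu_\rho)$ has Kantorovich potentials such that $\lVert\phi\rVert_\infty+\lVert\psi\rVert_\infty\lessapprox L^{5/6}$.
\end{lemm}

\begin{proof}
Let $j=\lceil L^{1/6}\rceil$ and $p=\lceil L^{1/2}\rceil$, and let $B_1,B_2$ be two blocks of $j\times j$ boxes. Their diameter and the number $pj^2$ are both of order $L^{5/6}$. Starting from $\mu_\rho$, remove $p$ points chosen at random in each box of $B_2$, and add $p$ new uniform points in each box of $B_1$. The result has the law of $\mu_{\rho'}$, where
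\[\rho'=\rho+\frac p{r^2}\,(\mathbf 1_{B_1}-\mathbf 1_{B_2}).\]
We have $p/r^2\le1/r$ and $|\nabla G*(\rho'-\rho)|\lesssim1$, so $\rho'$ is $2b$-tame. Moreover $\lVert\rho'-\rho\rVert_{-1}^2\lesssim(pj^2)^2\log N\lessapprox L^{5/3}$. By \eqref{eq:subgradient}, \eqref{eq:concentration} and Lemma \ref{lem:profile}, with overwhelming probability
\[(\mu_{\rho'}-\mu_\rho)(\phi)\le F(\mu_{\rho'},\nu_\rho)-F(\mu_\rho,\nu_\rho)\lessapprox L^{5/3}.\]
The left-hand side is at least $pj^2(\inf_{B_1}\phi-\sup_{B_2}\phi)$, and $\phi$ varies by $\tO(L^{5/6})$ on a block. A union bound over the pairs of blocks shows that the oscillation of $\phi$ is $\tO(L^{5/6})$. We add opposite constants to $\phi$ and $\psi$ so that $\phi$ vanishes somewhere, and note that $\lVert\psi\rVert_\infty\le\lVert\phi\rVert_\infty$.
\end{proof}

\subsection{Conclusion of the proof}

Fix a $b$-tame profile $\rho_0$ on $T$; one exists, since the profile of a uniform sample is likely to be $b$-tame. Its periodic lift to $T'$, still denoted by $\rho_0$, is $b$-tame as well.

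We use a variant of the boundary functional of Barthe and Bordenave \cite{BB}. Let $\cD_1,\dots,\cD_q$ be the copies of $\cD$, each with its Euclidean distance. Consider the partial matchings between the points of $\mu_{\rho_0}$ and of $\nu_{\rho_0}$ in $\cD_k$ which leave unmatched only points within distance $\ell$ of $\partial\cD_k$. Let $J_k$ be the least quadratic cost of such a matching, or $0$ if there is none. The law of $J_k$ depends neither on $k$ nor on $\Gamma'$.

With overwhelming probability, the optimal matching on $T'$ has no edge longer than $\ell$. Its edges contained in $\cD_k$ then form a competitor for $J_k$, so that $\sum_kJ_k\le F(\mu_{\rho_0},\nu_{\rho_0})$. Conversely, the partial matchings that attain the $J_k$ leave $\tO(L)$ points unmatched, because both measures are within $\wass_\infty$-distance $12b$ of $\lambda$. Summing $\phi(x)+\psi(y)\le|x-y|^2$ over the matched pairs, and using Lemma \ref{lem:potential} for the other points, we get
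\[F(\mu_{\rho_0},\nu_{\rho_0})=\mu_{\rho_0}(\phi)+\nu_{\rho_0}(\psi)\le\sum_kJ_k+\tO(L^{11/6}).\]
Hence $f(\rho_0,\rho_0)=q\esp[J_1]+\tO(L^{11/6})$.

Now let $\mu,\nu$ be two independent uniform samples of $T'$, with profiles $\rho,\sigma$. Conditioning on the profiles and applying Lemma \ref{lem:profile}, we get
\[\esp[F(\mu,\nu)]=q\esp[J_1]+\esp\big[\lVert\rho-\sigma\rVert_{-1}^2\big]+\tO(L^{11/6}).\]
Each profile is a sum of $qN$ independent terms $\mathbf 1_Q/r^2$, with $Q$ a uniformly chosen box. If $Z,Z'$ are independent and uniform in one box, it follows that $\esp[\lVert\rho-\sigma\rVert_{-1}^2]=2qN\esp[G(Z-Z')]$. The function $G-G_\infty$ is smooth and even near $0$, so by scaling
\[G(Z-Z')=G_\infty(Z-Z')+R(\Gamma')+O(r^2/L^2).\]
Dividing by $qN$, we arrive at
\[H_2(\Gamma')=\frac{\esp[J_1]}N+2\esp[G_\infty(Z-Z')]+\tO(L^{-1/6}).\]
The first two terms on the right do not depend on $\Gamma'$. This proves Proposition \ref{prop:cover2}, and with it Theorem \ref{th:two}.\qed

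%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
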